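# Neutral centers in higher dimensions and the higher-rank Verjovsky conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bonatti and Zhang constructed an invariant center metric for transitive partially hyperbolic diffeomorphisms with one-dimensional topologically neutral center, and classified these maps on 3-manifolds. We construct the metric for centers of every dimension. We extend the classification to manifolds of every dimension when the center and one strong bundle are lines; a third family of models appears. The same proof shows that every faithful codimension one Anosov action of $\mathbb R^k$, $k\ge2$, on a closed manifold of dimension at least $k+3$ is the suspension of an affine action on a torus.

## 1. Introduction

Let $M$ be a closed connected manifold and $f$ a $C^1$ partially hyperbolic diffeomorphism, with splitting $TM=E^s\oplus E^c\oplus E^u$ into nonzero bundles. The center is *topologically neutral* if for every $\varepsilon>0$ there is $\delta>0$ such that all forward and backward iterates of a center path of length at most $\delta$ have length at most $\varepsilon$. Such an $f$ is dynamically coherent [HHU, Theorem 7.5]. We write $W^*$ for the invariant foliations, $d^*$ for their leafwise distances, and $W^*_R(x)$ for leafwise balls.

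### Known results

Bonatti and Zhang [BZ] proved the following for transitive $f$ with topologically neutral center and $\dim E^c=1$.

* There is a continuous length metric along center leaves, invariant under $f$ and under stable and unstable holonomies. If $f$ preserves an orientation of $E^c$, this gives a continuous *center flow*. It commutes with $f$ and preserves $W^s$ and $W^u$.
* If $\dim M=3$, then up to finite covers and iterates, $f$ is conjugate to a rotation extension of a hyperbolic automorphism of $\mathbb T^2$, or to the time-one map of a topological Anosov flow.

Espitia, Martinchich and Potrie [EMP], and independently Feng [Fe], obtained a dichotomy between skew products and discretized Anosov flows under the weaker assumption of a quasi-isometric center action. Their theorems also concern dimension three. In higher dimensions, Bohnet [Bo] treated uniformly compact center foliations with $\dim E^u=1$.

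A locally free action of $\mathbb R^k$ is a *codimension one Anosov action* if some element is partially hyperbolic with $E^c$ tangent to the orbits and $\dim E^u=1$. Extending a conjecture of Verjovsky, Barbot and Maquera conjectured that irreducible such actions with $\dim M\ge k+3$ are suspensions of linear actions on tori. Partial results are in [BM1, BM2, LMV]. For $k=1$ the conjecture was recently disproved by Fenley, Mann and Potrie [FMP]. To my knowledge the case $k\ge2$ has remained open.

### New results

**Theorem A.** *Let $f$ be transitive with topologically neutral center of any dimension. There exist a simply connected homogeneous Riemannian manifold $Y=G/K$, with $G$ a Lie group and $K$ compact, and a set $P$ of continuous maps $Y\to M$, compact in the compact-open topology, such that:*

1. *each $p\in P$ is a covering of a center leaf, and the elements of $P$ covering any given leaf form exactly one $G$-orbit under precomposition;*
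2. *$f\circ P=P$.*

*The resulting locally homogeneous length metrics on center leaves vary continuously on $M$. They are preserved by $f$ and by local stable and unstable holonomies.*

The $G$-action on $P$ commutes with $f$ and replaces the center flow. The smooth structure that $Y$ induces on a leaf need not be compatible with the original one, even when $\dim E^c=1$; see the example in [BZ, §2].

**Theorem B.** *Let $f$ be transitive with topologically neutral center, with $\dim E^c=\dim E^u=1$ and $\dim E^s=n\ge2$. Suppose that $f$ preserves orientations of $E^c$ and $E^u$. Then one of the following holds.*

1. *The center leaves are the orbits of a free continuous circle action commuting with $f$. The map induced on $M/S^1$ is conjugate to a hyperbolic automorphism of $\mathbb T^{n+1}$.*
2. *An iterate of $f$ is the time-one map of a transitive topological Anosov flow.*
3. *The map $f$ is topologically conjugate to*
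$$[v,t]\longmapsto[Av,t+\theta]\quad\text{on}\quad (\mathbb T^{n+1}\times\mathbb R)/\big((v,t+1)\sim(Bv,t)\big).$$
*Here $\theta$ is irrational, and $A,B$ are commuting affine automorphisms whose linear parts generate a group isomorphic to $\mathbb Z^2$ containing a hyperbolic element.*

In case 2 the flow is continuous, its orbits are the center leaves, and it preserves $W^s$ and $W^u$. It shrinks unit stable balls exponentially in forward time and unit unstable balls exponentially in backward time.

The orientation hypothesis can always be arranged by taking a finite cover and an iterate, which preserves transitivity [BZ, Proposition 1.4]. We may also replace $f$ by $f^{-1}$. So **Theorem B classifies all transitive partially hyperbolic diffeomorphisms of 4-manifolds with one-dimensional topologically neutral center**, in the same sense as [BZ] does for 3-manifolds.

Case 3 occurs for every $n\ge2$, by a standard construction. Take a totally real number field of degree $n+1$. Let $A$ and $B$ be multiplication by two independent totally positive units, with conjugates $a_i$ and $b_i$, such that exactly one $a_i$ exceeds $1$. In the metric $\sum b_i^{2t}dv_i^2+dt^2$, the map has rates $a_ib_i^\theta$ and is isometric along $\partial_t$. For small irrational $\theta$ it is partially hyperbolic, and it is ergodic by the Hopf argument. It has noncompact center leaves, and no iterate fixes every center leaf. Thus the three-dimensional dichotomy fails in every higher dimension.

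**Theorem C.** *Let $k\ge2$ and $\dim M\ge k+3$. Every smooth faithful codimension one Anosov action of $\mathbb R^k$ on $M$ is topologically conjugate to the suspension of an action of a lattice of $\mathbb R^k$ by affine automorphisms of a torus. A finite cover is the suspension of a linear action.*

Irreducible actions in the sense of [BM1] are faithful. So Theorem C proves the Barbot–Maquera conjecture for all $k\ge2$, with "linear" read as "affine" or understood up to a finite cover.

### Tools and credits

Besides [BZ] and standard invariant manifold theory [HPS], we use the following results.

* A second countable locally compact group acting continuously, faithfully and transitively on a connected manifold is a Lie group [MZ, §6.3].
* A foliation of a compact manifold with a leaf of subexponential growth has a nonzero holonomy-invariant transverse Radon measure ([P1]; see [CC, Chapter 12] for foliations that are only transversely continuous).
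* A solvable fundamental group of a closed aspherical manifold is polycyclic [Bi].
* If $f$ has a uniformly compact invariant center foliation and $E^u$ is an oriented line bundle, then the center leaf space is a torus, on which $f$ is conjugate to a hyperbolic automorphism [Bo].
* For a codimension one Anosov action of $\mathbb R^k$ with $\dim M\ge k+3$, the compact orbits are dense [BM1, Theorem 2 and Proposition 1].

Section 2 builds on the limit maps of [BZ]. The measures in Section 3 are versions of those of Margulis [Ma]. Using the elements that are isometric along $W^u$ is an idea of Katok and Spatzier [KS]. Lemma 4.3 is in the spirit of Ghys [Gh], and Section 5 follows ideas of Plante [P2] and Franks [Fr]. The main new steps are Lemma 4.4 and Proposition 4.5.

## 2. Proof of Theorem A

Let $\mathcal C_\varepsilon=\{(x,y):d^c(x,y)\le\varepsilon\}$, a compact subset of $M\times M$. Fix $\varepsilon_0$ so small that center balls of radius $10\varepsilon_0$ lie in plaques and $d\le d^c\le2d$ on $\mathcal C_{10\varepsilon_0}$. Put
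$$\rho(x,y)=\sup_{j\in\mathbb Z}d(f^jx,f^jy).$$
This is a lower semicontinuous $f$-invariant metric with $\rho\ge d$. By neutrality, $\rho\to0$ uniformly as $d^c\to0$.

**Lemma 2.1.** *There is $\delta_1>0$ such that, if $x$ is forward recurrent and $y,y'\in W^c_{\delta_1}(x)$, then*
$$\rho(y,y')=\limsup_{j\to+\infty}d(f^jy,f^jy').$$
*The same holds with time reversed.*

*Proof.* Let $\delta_0\le\varepsilon_0$ be the neutrality constant for $\varepsilon_0$. The set
$$Q=\{y:d^c(x,y)\le\varepsilon_0,\ \rho(x,y)\le\delta_0/2\}$$
is compact and contains a center ball about $x$ of uniform radius $\delta_1$. Its points are within center distance $\delta_0$ of $x$, and the maps $f^j|_Q$ are equicontinuous.

Consider the uniform limits $F=\lim f^{j_i}|_Q$ with $j_i\to+\infty$ and $F(x)=x$. By lower semicontinuity of $\rho$, they map $Q$ into itself. They form a nonempty compact semigroup. Each is injective: if $F(y)=F(y')$, then $d^c(f^{j_i}y,f^{j_i}y')\to0$, and neutrality forces $y=y'$.

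A compact semigroup contains an idempotent, and an injective idempotent is the identity. Hence $f^{j_i}|_Q\to\mathrm{id}$ for some $j_i\to+\infty$. For every $j$ we then have $d(f^jy,f^jy')=\lim_i d(f^{j+j_i}y,f^{j+j_i}y')$. ∎

**Lemma 2.2.** *For some $\delta\in(0,\varepsilon_0)$ there is a continuous symmetric function $\bar\rho\ge d$ on $\mathcal C_\delta$ that vanishes on the diagonal. It satisfies the triangle inequality and $\bar\rho(f^jx,f^jy)=\bar\rho(x,y)$ whenever all pairs involved lie in $\mathcal C_\delta$.*

*Proof.* Let $\mathcal N$ be the invariant residual set of points with both half-orbits dense. Take $\delta$ sufficiently small. For $x,z\in\mathcal N$ with $d(x,z)\le7\delta$, put
$$x'=W^s_{loc}(x)\cap W^{cu}_{loc}(z),\qquad z'=W^u_{loc}(z)\cap W^c_{loc}(x').$$
The forward orbit of $x'$ and the backward orbit of $z'$ are dense.

Let $g:W^c_{3\delta}(x)\to W^c_{loc}(z)$ be the stable holonomy to the plaque of $x'$ and $z'$, followed by the unstable holonomy. Stable holonomy preserves the forward limsup in Lemma 2.1, and unstable holonomy preserves the backward one. Applying that lemma at $x,x',z',z$ shows that $g$ preserves $\rho$.

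Let $\mathcal D$ be the set of pairs contained in $W^c_{3\delta}(x)$ for some $x\in\mathcal N$. Suppose that $(y,y')$ and $(w,w')$ are close pairs in $\mathcal D$, with base points $x$ and $z$. By continuity of the holonomies, $g(y)$ and $g(y')$ are close to $w$ and $w'$ within the plaque of $z$. So $\rho(y,y')=\rho(gy,gy')$ is close to $\rho(w,w')$.

Thus $\rho|_{\mathcal D}$ is uniformly continuous, and it extends continuously to $\overline{\mathcal D}\supset\mathcal C_\delta$. The stated properties follow by approximating pairs and triples by ones whose first point lies in $\mathcal N$. ∎

Choose $r>0$ so that all iterates of center paths of length at most $4r$ have length at most $\delta$. Let $\pi_L:\tilde L\to L$ be the universal cover of a center leaf, with the lifted distance $d^c$. Call $y,y'\in\tilde L$ *adjacent* if $d^c(y,y')\le\delta$ and $\bar\rho(\pi_Ly,\pi_Ly')<r$. Adjacent points satisfy $d^c<2r$.

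Let $D(y,y')$ be the infimum of the sums of $\bar\rho$ along chains of adjacent points. Then $D\ge d^c/2$. By the triangle inequality, $D<r$ exactly on adjacent pairs, and there $D=\bar\rho$. So $D$ is a proper metric inducing the topology of $\tilde L$. Deck transformations and lifts of $f$ are $D$-isometries.

Fix a leaf $L_0$ meeting $\mathcal N$. Put $Y=(\tilde L_0,D)$ and $G=\operatorname{Isom}(Y,D)$. Let $P$ consist of all maps $\pi_L\circ\iota$, where $L$ is a center leaf and $\iota:Y\to\tilde L$ is a surjective isometry. Clearly $f\circ P=P$.

**Lemma 2.3.** *The set $P$ is compact.*

*Proof.* Its elements are 2-Lipschitz, so it suffices to show that a limit $p$ of maps $p_i\in P$ belongs to $P$. For adjacent $y,y'$ we have $(py,py')\in\mathcal C_{2r}$ and $\bar\rho(py,py')=D(y,y')$. Hence $p$ maps continuously into one leaf $L$ and lifts to $\iota:Y\to\tilde L$.

The map $p$ is injective on each open $D$-ball $B(y,r)$. Indeed, $p_i$ identifies this ball with a subset of one plaque, so two points whose images under $p_i$ have the same limit are at $D$-distance zero.

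Let $z\in B(\iota y,r)$. Project a path of length less than $2r$ from $\iota y$ to $z$, and approximate it in $C^1$ by center paths starting at $p_i(y)$. Their lifts through $p_i$, starting at $y$, are equicontinuous by uniform continuity of $\bar\rho$. A limit of these lifts ends at a point $y'\in B(y,r)$ with $\iota y'=z$.

Since also $p(B(y,r))\subset\pi_L(B(\iota y,r))$ and $p$ is injective on $B(y,r)$, the map $\iota$ sends $B(y,r)$ bijectively onto $B(\iota y,r)$. It preserves distances between adjacent points. It is therefore a covering, hence a homeomorphism. It preserves adjacency in both directions, so it is an isometry. ∎

Fix $o\in Y$. The set $\{p(o):p\in P\}$ is compact and invariant. Choosing $o$ above a point of $\mathcal N$ shows that it equals $M$. So every leaf is covered by an element of $P$, which gives property 1.

Applying this to the points of $L_0$ and composing with deck transformations shows that $G$ is transitive on $Y$. The isometry group of a proper metric space is second countable and locally compact, with compact stabilizers. By [MZ], $G$ is a Lie group and $Y=G/K$, where $K$ is the stabilizer of $o$.

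Choose a $G$-invariant Riemannian metric on $Y$. By property 1 it descends to a well-defined length metric $\ell$ on each leaf. By property 2, $f$ preserves $\ell$.

For small $\delta'$, each pair in $\mathcal C_{\delta'}$ has the form $(p(o),p(v))$ with $v$ near $o$. Since every $p$ is injective on $B(o,r)$, the $\ell$-distance of this pair is the Riemannian distance from $o$ to $v$. Compactness of $P$ then gives continuity of $\ell$ on $\mathcal C_{\delta'}$.

Finally, two sufficiently short center pairs related by stable holonomy stay in $\mathcal C_{\delta'}$ and are forward asymptotic. Invariance and uniform continuity show that they have the same $\ell$-distance. Unstable holonomy is symmetric. This proves Theorem A. ∎

## 3. Abelian actions with a one-dimensional unstable bundle

In Sections 3–5 we make the following assumptions.

**(H1)** The map $f$ is a dynamically coherent $C^1$ partially hyperbolic diffeomorphism, and every point is nonwandering. The bundle $E^u$ is a line bundle with an $f$-invariant orientation, and $\dim E^s=n\ge2$.

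**(H2)** There is a continuous locally free action $\varphi$ of $\mathbb R^k$ whose orbits are the center leaves. It commutes with $f$ and permutes the leaves of $W^s$ and of $W^u$.

The group $\mathcal A=\mathbb Z\times\mathbb R^k$ acts by $(j,t)\mapsto f^j\varphi_t$. Let $\Lambda_0$ be the kernel of this action.

**Theorem 3.1.** *Suppose that $\operatorname{rank}\Lambda_0\le k-1$. Then the action is topologically conjugate to a suspension $(\mathcal A\times\mathbb T^{n+1})/\Lambda$, where $\Lambda\subset\mathcal A$ is a lattice acting affinely on the torus. Some element of $\Lambda$ is hyperbolic, and a finite-index subgroup has a fixed point.*

We use an adapted metric, so that $f$ contracts $E^s$ and $f^{-1}$ contracts $E^u$ by a factor $\lambda<1$.

For $|t|\le1$, the images under $\varphi_t$ of unit stable balls have uniformly bounded stable diameter. Hence there is $j_0$ such that, for $a=f^j\varphi_t$ with $j\ge j_0$ and $|t|\le1$, the map $f^{-1}a$ preserves the relation $d^s\le1$. For such $a$,
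$$d^s(a^ix,a^iy)\le\lambda^i\big(d^s(x,y)+1\big),\qquad i\ge0.\tag{3.1}$$

**Lemma 3.2.** *A nonempty closed $\mathcal A$-invariant set $Z$ saturated by $W^u$, or by $W^s$, equals $M$.*

*Proof.* In the first case $Z$ is $W^{cu}$-saturated, so $U=\bigcup_{z\in Z}W^s_1(z)$ is a neighborhood of $Z$. Its forward iterates converge uniformly to $Z$. A point of $\operatorname{int}U\setminus Z$ would therefore be wandering. Hence $Z$ is open, and $Z=M$. The second case is symmetric. ∎

**Lemma 3.3.** *There are a continuous homomorphism $\chi:\mathcal A\to\mathbb R$ with $h:=\chi(f)>0$, and nonatomic Radon measures $\mu$ of full support on the unstable leaves, with these properties.*

1. *$\mu(aJ)=e^{\chi(a)}\mu(J)$ for $a\in\mathcal A$.*
2. *The measure $m=e^{\chi(t)}dt\,d\mu(z)$, defined on $W^{cu}$-leaves in the charts $(t,z)\mapsto\varphi_tz$, is invariant under stable holonomy and satisfies $m(aE)=e^{\chi(a)}m(E)$.*
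3. *The measures of unstable arcs of any fixed length are bounded above and away from zero.*

*Proof.* Stable leaves have polynomial growth, since $O(\log R)$ iterates send a stable ball of radius $R$ into a unit ball. So the cone of invariant transverse measures for $W^s$ is nonzero. Regard its elements as Radon measures on $W^{cu}$-leaves. The cone has a weakly compact convex base, obtained by normalizing against a nonnegative test function that is positive somewhere on every stable leaf.

The group $\mathcal A$ acts on this cone. Take a minimal nonzero closed convex invariant subcone. By Schauder–Tychonoff, each $a\in\mathcal A$ has an eigenvector in it. Since $\mathcal A$ is abelian, the eigenvectors with that eigenvalue form an invariant subcone, which by minimality is the whole subcone. We obtain $m\ne0$ with $m(aE)=e^{\chi(a)}m(E)$ for all $a$. Integrating a test function shows that $\chi$ is continuous. By Lemma 3.2, $m$ has full support.

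In the stated charts, $e^{-\chi(t)}m$ is invariant under translations in $t$. This defines $\mu$ and gives properties 1 and 2.

Stable holonomy commutes with $\varphi$, so in these charts it has the form $(t,z)\mapsto(t+\tau(z),z')$. If $z\mapsto z'$ sends an unstable arc $J$ to $J'$, then property 2 gives
$$\mu(J')=\int_Je^{-\chi(\tau(z))}\,d\mu(z).\tag{3.2}$$
For nearby arcs $\tau$ is small, so property 3 follows from full support and compactness.

The images $f^jJ$ contain arbitrarily many disjoint unit arcs, so $h>0$. The forward images of an atom would have unbounded mass, contradicting property 3. ∎

Let $u_r$ move points a signed $\mu$-distance $r$ along unstable leaves. By (3.2) and property 3, this is a continuous flow on $M$. It satisfies
$$a\,u_r=u_{e^{\chi(a)}r}\,a.\tag{3.3}$$
By transversality, the maps $(t,r,y)\mapsto\varphi_tu_ry$, with $(t,r)$ small and $y\in W^s_{loc}(x)$, are charts of uniform size on $M$. We call them *product charts*.

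Put $H=\ker\chi$, and let $\Lambda_p\subset\mathcal A$ denote the stabilizer of $p$.

**Lemma 3.4.** *For a dense set of points $p$, the group $\Lambda_p$ is a lattice and contains an element $a$ satisfying (3.1) with $\chi(a)>0$.*

*Proof.* Near any point there are $x$ and arbitrarily large $j$ with $f^jx$ arbitrarily close to $x$. Apply $f^j$ to a small closed stable disc about $x$, and project back to the disc in a product chart. Brouwer's theorem gives $y$ with $f^jy=\varphi_tu_ry$, where $t$ and $r$ are small.

Put $a=f^j\varphi_{-t}$ and $\kappa=e^{\chi(a)}\ge2$. Then $au_by=u_{\kappa b+r}y$, so $a$ fixes the nearby point $p=u_{-r/(\kappa-1)}y$.

In a product chart at any fixed point of $a$, the map $a$ reads $(t,r,y)\mapsto(t,\kappa r,ay)$. By (3.1), the nearby fixed points form a single center plaque. So the compact $\mathcal A$-invariant set $\operatorname{Fix}(a)$ is a finite union of compact $\varphi$-orbits. Hence $\Lambda_p$ is a lattice. ∎

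The first assertion of the next lemma is a form of the reduction in [BM1].

**Lemma 3.5.** *An element of $H$ with a fixed point acts trivially. If $\operatorname{rank}\Lambda_0\le k-1$, then $\chi(\mathbb R^k)=\mathbb R$, and every continuous $H$-invariant function on $M$ is constant.*

*Proof.* Elements of $H$ commute with $u_r$. Their fixed sets are therefore closed, $\mathcal A$-invariant and $W^u$-saturated, and Lemma 3.2 applies.

For $p$ as in Lemma 3.4 we thus have $\Lambda_p\cap H=\Lambda_0$. Since $\Lambda_p$ has rank $k+1$, the group $\chi(\Lambda_p)$ has rank at least two, so it is dense in $\mathbb R$. In particular $\chi(\mathcal A)$ is not cyclic, and $\chi(\mathbb R^k)=\mathbb R$. It follows that $H\Lambda_p$ is dense in $\mathcal A$, so $Hp$ is dense in $\mathcal Ap$.

A continuous $H$-invariant function is therefore $f$-invariant on a dense set, and hence everywhere. It is likewise $\varphi$-invariant. Being $f$-invariant, it is constant along stable and unstable leaves. So it is constant in product charts, and hence on $M$. ∎

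From now until the end of Section 5, assume $\operatorname{rank}\Lambda_0\le k-1$.

## 4. The flow $u_r$ preserves the stable foliation

The obstruction is a temporal function. We show that if it is nonzero, it must be rough. Higher rank then allows us to reproduce this roughness at every point and scale, which creates too many separated points in a stable leaf.

### The temporal function

Let $y\in W^s(x)$ and let $J\ni0$ be an interval. We say that $\tau_{xy}$ is *defined on $J$* if there are continuous functions $\tau_{xy}:J\to\mathbb R^k$ and $\sigma_{xy}:J\to\mathbb R$, vanishing at $0$, such that
$$y_r:=\varphi_{\tau_{xy}(r)}u_{\sigma_{xy}(r)}y\in W^s(u_rx)$$
and $d^s(u_rx,y_r)$ is locally bounded on $J$.

Near each parameter, a large iterate of $f$ turns $u_rx\mapsto y_r$ into a local stable holonomy. So these functions are unique. From (3.2), (3.3) and uniqueness we obtain
$$\sigma_{xy}'=e^{-\chi\circ\tau_{xy}},\tag{4.1}$$
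$$\tau_{ax,ay}(e^{\chi(a)}r)=\tau_{xy}(r),\tag{4.2}$$
$$\tau_{xz}=\tau_{xy}+\tau_{yz}\circ\sigma_{xy},\tag{4.3}$$
$$\tau_{u_bx,y_b}(r)=\tau_{xy}(b+r)-\tau_{xy}(b).\tag{4.4}$$
In each formula the left side is defined wherever the right side is.

As $d^s(x,y)\to0$, the function $\tau_{xy}$ is eventually defined on any given compact interval. Both $\tau_{xy}$ and $d^s(u_rx,y_r)$ tend to zero there, uniformly in $x$. This follows from local product structure and uniform continuity of the flow $u$.

By local freeness and compactness, there are $\varepsilon_1\in(0,\frac12)$ and $c>0$ such that
$$d(z,\varphi_vz)\ge c\quad\text{for all }z\in M\text{ and }\varepsilon_1\le|v|\le2\varepsilon_1.$$
Fix a small $\delta\in(0,1)$ such that, whenever $d^s(x,y)\le\delta$, the function $\tau_{xy}$ is defined on $[-1,1]$ and there
$$|\tau_{xy}|\le\varepsilon_1,\qquad\tfrac12\le\sigma'_{xy}\le2,\qquad d^s(u_rx,y_r)\le1.$$
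Set
$$\omega(r)=\sup\{|\tau_{xy}(t)|:d^s(x,y)\le\delta,\ |t|\le\min(r,1)\}.$$
We will prove that $\omega\equiv0$.

**Lemma 4.1.** *There are $\alpha\in(0,1)$ and $C$ such that $\omega(r)\le Cr^\alpha$, and*
$$|\tau_{xy}(t)-\tau_{xy}(t')|\le2\omega(C|t-t'|)\tag{4.5}$$
*whenever $d^s(x,y)\le\delta$ and $t,t'\in[-1,1]$.*

*Proof.* Let $|t|\le e^{-2jh}$ and $\tau=\tau_{xy}(t)$. Consecutive points of the list
$$y,\quad x,\quad u_tx,\quad y_t,\quad\varphi_\tau y$$
are joined alternately by stable paths of bounded length and unstable arcs of measure $O(|t|)$.

Apply $f^j\varphi_v$ with $|v|\le1$. The stable distances become $O(\lambda^j)$. The unstable arcs now have measure $O(e^{-jh})$. Their images under a further $f^j$ have bounded length, so they too have length $O(\lambda^j)$. With $z=f^jy$ we get
$$d(\varphi_vz,\varphi_{v+\tau}z)\le C\lambda^j\qquad(|v|\le1).$$

If $\tau\ne0$, choose an integer $N$ with $\varepsilon_1\le N|\tau|\le2\varepsilon_1$. Summing over $v=0,\tau,\dots,(N-1)\tau$ gives $c\le NC\lambda^j$. Hence $|\tau|=O(\lambda^j)$, which proves the Hölder bound.

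For (4.5), use (4.4), and then (4.2) with a fixed iterate of $f$ that contracts stable distances by the factor $\delta$. ∎

Write $[\,\cdot\,]$ for the $\alpha$-Hölder seminorm. By Lemma 4.1 and (4.2), $[\tau_{xy}]\to0$ on every compact interval as $d^s(x,y)\to0$.

### Counting in stable leaves

**Lemma 4.2.** *For $R,\varepsilon>0$ there is $C$ with the following property. If $j\ge0$, $E\subset W^s_R(x)$, and $f^{-j}E$ is $\varepsilon$-separated for $d^s$, then $\#E\le Ce^{jh}$.*

*Proof.* We may assume that $\varepsilon$ is small. Covering by boundedly many balls, we may also assume that $R$ is small. Write $\Delta_\eta(z)=\{\varphi_tu_rz:|t|,|r|\le\eta\}$. Fix a small $\eta$ and finitely many points $z_i$ such that every stable ball of radius $\varepsilon/3$ meets some $\Delta_\eta(z_i)$.

For each $y\in E$, choose $y'\in\bigcup_if^j\Delta_\eta(z_i)$ with $d^s(f^{-j}y,f^{-j}y')\le\varepsilon/3$. These points are distinct and lie in $W^s_{R+\varepsilon}(x)$.

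For a small $\eta'$ independent of $j$, the boxes $\Delta_{\eta'}(y')$ are disjoint, as a product chart shows. They all have the same positive $m$-measure. Since $f^{-j}\Delta_{\eta'}(y')\subset\Delta_{\eta'}(f^{-j}y')$, each lies in some $f^j\Delta_{2\eta}(z_i)$. The latter sets have total measure $O(e^{jh})$. ∎

The next lemma is where $n\ge2$ is used.

**Lemma 4.3.** *Choose $\beta\in(0,1)$ with $\lambda e^{(1-\beta)h}<1$. If $\omega(r)=O(r^\beta)$, then $\omega\equiv0$.*

*Proof.* Fix $x$ and $|t|\le1$, and consider the continuous function $F(y)=\tau_{xy}(t)$ on $W^s_\delta(x)$. By Lemma 4.2, this ball is covered by $O(e^{jh})$ *cells*, each the $f^j$-image of an open stable ball of radius $\delta/2$. Each cell has diameter at most $\delta\lambda^j$. By (4.3) and (4.2), for large $j$ the oscillation of $F$ on a cell is at most $\omega(2e^{-jh})=O(e^{-\beta jh})$.

Take a straight segment in a $C^1$ chart of the open ball, and fix a small neighborhood of it. Since $n\ge2$, this neighborhood contains at least $c'\lambda^{-j}$ parallel translates of the segment such that no cell meets two of them. Here $c'>0$ does not depend on $j$.

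One of these translates meets only $O(\lambda^je^{jh})$ cells. The oscillation of $F$ along it is $O(\lambda^je^{(1-\beta)jh})$, which tends to zero. Letting $j\to\infty$ and then shrinking the neighborhood shows that $F$ is constant on the original segment. Thus $F\equiv F(x)=0$. ∎

### Moving a temporal function to any base point

**Lemma 4.4.** *Suppose that $\tau_0=\tau_{x_0y_0}$ is defined on $[-4,4]$, with $[\tau_0]\le K$ there. For every $\varepsilon>0$ there is $R$ such that every $x\in M$ has a point $y\in W^s_R(x)$ for which $\tau_{xy}$ is defined on $[-3,3]$ and there satisfies*
$$[\tau_{xy}]\le K+\varepsilon,\qquad|\tau_{xy}-\tau_0|\le\varepsilon.\tag{4.6}$$

*Proof.* For $0<\varepsilon\le1$, call $y\in W^s(x)$ *$\varepsilon$-good for $x$* if $\tau_{xy}$ is defined and satisfies (4.6) on $[-4+\varepsilon,4-\varepsilon]$. We impose no bound on $d^s(x,y)$. Let $\Psi(x)$ be the infimum of those $\varepsilon$ for which a good point exists, or $1$ if there is none. Then $\Psi(x_0)=0$, and $\Psi$ is $H$-invariant by (4.2).

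We claim that $\Psi$ is continuous. Any point near $x$ is reached by three small moves of the following kinds. Let $y$ be $\varepsilon$-good for $x$.

* For $x'=u_bx$, take $y'=y_b$. Then $\tau_{x'y'}(r)=\tau_{xy}(b+r)-\tau_{xy}(b)$.
* For $x'=\varphi_tx$, take $y'=\varphi_ty$. Then $\tau_{x'y'}(r)=\tau_{xy}(e^{-\chi(t)}r)$.
* For $x'\in W^s_{loc}(x)$, take $y'=y$. Then $\tau_{x'y'}=\tau_{x'x}+\tau_{xy}\circ\sigma_{x'x}$. On $[-4,4]$, the function $\tau_{x'x}$ has small Hölder norm and $\sigma_{x'x}$ is $C^1$-close to the identity.

Given $\eta>0$ with $\varepsilon+\eta\le1$, the point $y'$ is $(\varepsilon+\eta)$-good for $x'$ in each case, provided the move is small enough. The required smallness depends only on $K$ and $\eta$, and not on $d^s(x,y)$. This proves the claim.

By Lemma 3.5, $\Psi\equiv0$. So, for $\varepsilon\le1$, each $x$ has an $\varepsilon/2$-good point. The moves above then provide $\varepsilon$-good points, at bounded stable distance, for all points in a neighborhood of $x$. Compactness gives $R$. ∎

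### Vanishing

**Proposition 4.5.** *We have $\omega\equiv0$. Consequently, every $u_r$ permutes the stable leaves.*

*Proof.* Suppose that $\omega\not\equiv0$. By Lemma 4.3, $\omega(r)/r^\beta$ is unbounded. In particular $\alpha<\beta<1$.

**Step 1: a non-polynomial blow-up.** We select scales as in the classical construction of Pólya peaks. The numbers
$$S_i=\sup_{r>0}\frac{\omega(r)}{r^\alpha/i+r^\beta}$$
are finite and tend to infinity. Choose $r_i$ at which the quotient is at least $S_i/2$, and put $\eta_i=\omega(r_i)$. Then $r_i\to0$, $\eta_i\to0$, and
$$\omega(r_it)\le2\eta_i\max(t^\alpha,t^\beta)\qquad(t>0).$$

Choose pairs with $d^s(x_i,y_i)\le\delta$ and $\max_{|t|\le r_i}|\tau_{x_iy_i}(t)|\ge\eta_i/2$. Set $w_i(t)=\tau_{x_iy_i}(r_it)/\eta_i$ for $|t|\le1/r_i$. By (4.5),
$$|w_i(t)-w_i(t')|\le C\max(|t-t'|^\alpha,|t-t'|^\beta).$$
After passing to a subsequence, $w_i$ converges locally uniformly to a nonconstant function $w:\mathbb R\to\mathbb R^k$ of sublinear growth. In particular $w$ is not a polynomial.

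**Step 2: many independent temporal functions.** The functions
$$t\mapsto w(b+ct)-w(b),\qquad b\in\mathbb R,\ c>0,$$
span an infinite-dimensional space. Otherwise, together with the constants, they would span a finite-dimensional space invariant under translations and positive dilations. The translation group on that space would have generator $d/dt$. Dilation conjugates this operator to twice itself, so it would be nilpotent, and $w$ would be a polynomial.

Fix an integer $q>1/\alpha$, and choose linearly independent functions $v_1,\dots,v_q$ of this form. After a common dilation, they are independent on $[-1,1]$. So there is $c_0>0$ with
$$\max_{[-1,1]}\Big|\sum_l\nu_lv_l\Big|\ge c_0\qquad\text{for all }\nu\in\mathbb Z^q\setminus\{0\}.\tag{4.7}$$

By (4.4), (4.2) and surjectivity of $\chi$, each function $t\mapsto\eta_i(w_i(b+ct)-w_i(b))$ is the temporal function of some stable pair. Hence, for each $l$ and all large $i$, there is a temporal function on $[-4,4]$ that equals $\eta_iv_l+o(\eta_i)$ uniformly and has seminorm at most $K\eta_i$. The constant $K\ge1$ does not depend on $i$.

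**Step 3: choice of constants.** For an integer $N\ge1$, let $j\ge1$ be minimal such that $\vartheta=e^{-jh}$ satisfies
$$\vartheta^\alpha\le\min\Big(\frac12,\frac{c_0}{160\,qNK}\Big).$$
Then $\vartheta^{-1}=O(N^{1/\alpha})$. Since $q>1/\alpha$, we can fix $N$ such that
$$N^q>\vartheta^{-1}.\tag{4.8}$$
With $N$ and $j$ fixed, we take $\eta=\eta_i$ for a sufficiently large $i$.

**Step 4: $N^q$ moves from every point.** We claim that there is $R$ with the following property. For each $x\in M$ and $\nu\in\{1,\dots,N\}^q$, there is $T_\nu x\in W^s_R(x)$ such that $\tau=\tau_{x,T_\nu x}$ is defined on $[-2,2]$ and there satisfies
$$[\tau]\le4qNK\eta,\qquad\Big|\tau-\eta\sum_l\nu_lv_l\Big|\le\frac{c_0\eta}{10}.\tag{4.9}$$

Apply Lemma 4.4, with $\varepsilon=\eta^2$, to the $q$ temporal functions of Step 2. Starting at $x$, successively make $\nu_l$ of the resulting moves of type $l$, for $l=1,\dots,q$. There are at most $qN$ moves. On $[-3,3]$, each has temporal function $\eta v_l+o(\eta)$ and seminorm at most $2K\eta$.

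By induction using (4.1) and (4.3), the maps $\sigma$ from $x$ to the intermediate points are $O(\eta)$-close to the identity in $C^1([-2,2])$. So (4.3) applies at every stage. Precomposition with these maps at most doubles each seminorm, and changes each term by $O(\eta^{1+\alpha})$. This proves (4.9) for large $i$, uniformly in $x$.

**Step 5: too many separated points.** Given $x_0$ and a word $(\nu^0,\dots,\nu^{L-1})$ with letters in $\{1,\dots,N\}^q$, define
$$x_{e+1}=f^{je}\,T_{\nu^e}(f^{-je}x_e),\qquad0\le e<L.$$
The endpoint $x_L$ lies in $W^s_{R/(1-\lambda)}(x_0)$. By (4.2) and (4.9),
$$|\tau_{x_ex_{e+1}}|\le8qNK\eta\,\vartheta^{e\alpha}\quad\text{on }[-2,2].$$

These bounds sum to at most $16qNK\eta$. For small $\eta$, induction using (4.1) and (4.3) shows that every $\tau_{x_0x_e}$ is defined on $[-1,1]$, with $\sigma_{x_0x_e}([-1,1])\subset[-2,2]$. By the choice of $\vartheta$, the terms with $e\ge1$ contribute at most $c_0\eta/10$. Hence
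$$\Big|\tau_{x_0x_L}-\eta\sum_l\nu^0_lv_l\Big|\le\frac{c_0\eta}5\quad\text{on }[-1,1].$$

Let $z,z'$ be the endpoints of two words with different first letters. By (4.7),
$$\max_{[-1,1]}|\tau_{x_0z'}-\tau_{x_0z}|\ge c_0\eta/2.$$
When $d^s(z,z')$ is small, this difference equals $\tau_{zz'}\circ\sigma_{x_0z}$ and is uniformly small. So $d^s(z,z')\ge\varepsilon$ for some $\varepsilon>0$ independent of $x_0$, $L$ and the words.

If two words first differ in position $e$, apply this to their tails, starting at $f^{-je}x_e$. We get
$$d^s(f^{-jL}z,f^{-jL}z')\ge d^s(f^{-je}z,f^{-je}z')\ge\varepsilon.$$
Lemma 4.2 now gives $N^{qL}\le Ce^{jLh}=C\vartheta^{-L}$ for all $L$. This contradicts (4.8).

Thus $\omega\equiv0$. By (4.1), $u_ry\in W^s(u_rx)$ whenever $d^s(x,y)\le\delta$ and $|r|\le1$. Subdividing stable paths and time intervals gives the last assertion. ∎

## 5. Proof of Theorem 3.1

Fix $p$ and $a_0\in\Lambda_p$ as in Lemma 3.4. Put $S=W^s(p)$ and $\kappa=e^{\chi(a_0)}>1$.

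### The fibration

Let $\mathcal B=\mathcal A\ltimes\mathbb R$ be the group of elements $u_ra$, with multiplication given by (3.3). Its identity component is $\mathcal B_0=\mathbb R^k\ltimes\mathbb R$. By Proposition 4.5, $\mathcal B$ permutes the stable leaves. Let $\Gamma\subset\mathcal B$ be the stabilizer of $S$.

The map $\mathcal B_0\times S\to M$, $(b,y)\mapsto by$, is a covering. Indeed, consider a product chart $U\cdot W^s_{loc}(z)$, where $U$ is a neighborhood of the identity in $\mathcal B_0$. Its preimage is the disjoint union of the sheets
$$\{(b'b,\,b^{-1}y'):b'\in U,\ y'\in W^s_{loc}(z)\},$$
indexed by the $b\in\mathcal B_0$ with $b^{-1}z\in S$.

Since $\mathcal B_0\times S$ is contractible, $M$ is aspherical with fundamental group $\Gamma\cap\mathcal B_0$. This group is solvable, hence polycyclic by [Bi]. Its subgroup
$$\Pi=\{r\in\mathbb R:u_rS=S\}$$
is therefore finitely generated. Also $\kappa\Pi=\Pi$.

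We claim that the image $\Lambda$ of $\Gamma$ in $\mathcal A$ contains $\Lambda_p$ with finite index. First, $\Gamma\cap\mathcal A=\Lambda_p$, because $p$ is the only fixed point of $a_0$ in $S$. Next, for $\gamma=u_ra\in\Gamma$ we have
$$a_0\gamma a_0^{-1}\gamma^{-1}=u_{(\kappa-1)r}.$$
So $r$ lies in $(\kappa-1)^{-1}\Pi$, a group containing $\Pi$ with finite index. Finally, if $u_ra$ and $u_{r'}a'$ belong to $\Gamma$ and $r-r'\in\Pi$, then $a^{-1}a'\in\Gamma\cap\mathcal A$. This proves the claim, so $\Lambda$ is a lattice.

For $b\in\mathcal B$ and $y\in S$, send $by$ to the image of $b$ in $\mathcal A/\Lambda$. This defines a continuous equivariant map $M\to\mathcal A/\Lambda$. Its fiber through $p$ is the compact set $F=\bigcup_ru_rS$, and $M$ is the suspension $(\mathcal A\times F)/\Lambda$.

In a product chart, $F$ is given by $t=0$. So $F$ is a closed topological $(n+1)$-manifold. Its universal cover is $\Sigma=\mathbb R\times S$, with projection $(r,y)\mapsto u_ry$. The deck group is $\Pi$, acting by $\nu(r,y)=(r+\nu,u_{-\nu}y)$. Since $F$ is aspherical, $\Pi\cong\mathbb Z^{n+1}$.

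### Linearizing the fiber

The element $a_0$ lifts to $g(r,y)=(\kappa r,a_0y)$. Let $V=\Pi\otimes\mathbb R$. Let $\Phi:V\to V$ extend multiplication by $\kappa$ on $\Pi$, and let $b:V\to\mathbb R$ extend the inclusion of $\Pi$. Then $b\Phi=\kappa b$.

Choose a continuous $\Pi$-equivariant map $\psi_0:\Sigma\to V$. It is proper, and its image is at bounded distance from every point of $V$. Compactness of $F$ gives the following.

* (a) The maps $\psi_0g-\Phi\psi_0$ and $(r,y)\mapsto b\psi_0(r,y)-r$ are bounded.
* (b) A bound on $|\psi_0(r,y)-\psi_0(r,y')|$ implies a uniform bound on $d^s(u_ry,u_ry')$. To see this, move both points into a fixed compact subset of $\Sigma$ by a deck transformation.
* (c) The set $\psi_0(\{0\}\times S)$ is at finite Hausdorff distance from $\ker b$. This follows from (a), since a bounded change in $r$ changes $\psi_0$ by a bounded amount.

We show that $\Phi$ is hyperbolic. Its eigenvalue on $V/\ker b$ is $\kappa>1$. Suppose that $\xi:\ker b\to\mathbb C$ is a nonzero linear map with $\xi\Phi=\zeta\xi$ and $|\zeta|\ge1$. Let $\psi_1:S\to\ker b$ be $\psi_0(0,\cdot)$ followed by a linear projection. By (a) and (c),
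$$|\xi\psi_1(a_0y)|\ge|\xi\psi_1(y)|-C.$$

Follow a ray in $\ker b$ in unit steps. By (b) and (c), for each large $R$ this produces $y\in S$ with $|\xi\psi_1(y)|\ge R$ and $d^s(p,y)=O(R)$. By (3.1), $O(\log R)$ iterates of $a_0$ bring $y$ into $W^s_1(p)$. The displayed inequality then gives $R=O(\log R)$, which is absurd. So $\Phi$ is hyperbolic.

Summing the usual geometric series in the stable and unstable subspaces of $\Phi$, we can add a continuous $\Pi$-periodic map to $\psi_0$ and obtain $\psi$ with $\psi g=\Phi\psi$.

Suppose that $\psi(r,y)=\psi(r',y')$. Then the $\psi_0$-images of the two full $g$-orbits stay at bounded distance. By (a), $\kappa^i(r-r')$ is bounded, so $r=r'$. By (b), the backward $a_0$-orbits of $u_ry$ and $u_ry'$ stay at bounded stable distance. Then (3.1) gives $y=y'$.

Thus $\psi$ descends to a continuous injection $F\to V/\Pi$. By invariance of domain it is a homeomorphism, and it conjugates $a_0$ to $\Phi$.

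Every homeomorphism of the torus commuting with $\Phi$ is affine. Indeed, after subtracting a constant, the periodic part $\pi$ of a lift satisfies $\Phi\pi=\pi\Phi$, and boundedness forces $\pi=0$. Hence $\Lambda$ acts affinely. Its finite-index subgroup $\Lambda_p$ has a fixed point. ∎

## 6. Proofs of Theorems B and C

**Proof of Theorem B.** The center flow $\varphi$ of [BZ] gives (H1) and (H2) with $k=1$. We distinguish three cases according to the kernel $\Lambda_0\subset\mathbb Z\times\mathbb R$.

*Suppose that $\Lambda_0$ contains $(0,t)$ with $t\ne0$.* Then $\varphi$ is periodic and $\chi$ vanishes on $\mathbb R$. By Lemma 3.5, any $\varphi_s$ with a fixed point is the identity. So $\varphi$ induces a free circle action, and the center foliation is uniformly compact. Bohnet's theorem gives case 1.

*Suppose that $\Lambda_0$ contains $(j,-t)$ with $j\ge1$.* Then $f^j=\varphi_t$, and $t\ne0$. The rescaled flow $s\mapsto\varphi_{st}$ is transitive and preserves $W^s$ and $W^u$. It inherits exponential contraction from $f^j$ and $f^{-j}$. This is case 2.

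*Suppose that $\Lambda_0=0$.* Then Theorem 3.1 applies. Since $\mathcal A/\Lambda$ is connected, $\Lambda$ projects onto $\mathbb Z$. After rescaling time, it has a basis $(0,1),(1,-\theta)$. Put
$$B=\varphi_1|_F,\qquad A=\varphi_{-\theta}f|_F.$$
The map $[v,t]\mapsto\varphi_tv$ is the conjugacy required in case 3. Transitivity makes $\theta$ irrational.

If an element of $\Lambda$ has trivial linear part, then some positive power of it is a translation with a fixed point. That power acts trivially on $F$, hence on $M$, so the element is zero. Thus the linear parts of $A$ and $B$ generate $\mathbb Z^2$. ∎

**Proof of Theorem C.** Let $f=\varphi_a$ be an Anosov element with $\dim E^u=1$. Then $\dim E^s\ge2$. Compact orbits are dense by [BM1], and $f$ acts on each as a torus translation. So every point is nonwandering. Dynamical coherence and (H2) are standard for Anosov actions [HPS].

First suppose that $E^u$ is orientable. Since $\varphi$ is faithful, $\Lambda_0=\mathbb Z(1,-a)$, which has rank $1\le k-1$. Theorem 3.1 exhibits $\varphi$ as the suspension of an affine action of the lattice $\Lambda/\Lambda_0\subset\mathbb R^k$.

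Otherwise, apply this to the double cover orienting $E^u$. The deck involution permutes the torus fibers, since these are the classes of points joined by stable and unstable paths.

Suppose that it preserved $F$. A lift to $\mathbb R\times S$ would then reverse the order of the stable leaves $\{r\}\times S$, and so preserve one of them. The corresponding stable leaf would doubly cover a stable leaf of $M$. This is impossible, because stable leaves are simply connected.

Hence $F$ projects homeomorphically to a torus in $M$ whose $\varphi$-translates partition $M$. Its stabilizer contains that of $F$ with index at most two, so it is a lattice. This lattice commutes with the hyperbolic element $a_0$ and therefore acts affinely. Again $\varphi$ is its suspension.

In both cases, a finite-index subgroup fixes a point of the torus. Its suspension is the required finite cover. ∎
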